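\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\Sp{\mathbb{S}^{d-1}}
\newcommand\cP{\mathcal{P}}
\newcommand\cE{\mathcal{E}}
\newcommand\cN{\mathcal{N}}
\newcommand\cU{\mathcal{U}}
\newcommand\cM{\mathcal{M}}
\newcommand\cF{\mathcal{F}}
\newcommand\cW{\mathcal{W}}
\newcommand\sV{\mathscr{V}}
\newcommand\sH{\mathscr{H}}
\newcommand\br{\boldsymbol{\rho}}
\newcommand\Op{\operatorname{Op}_h}
\newcommand\WF{\operatorname{WF}_h}
\newcommand\supp{\operatorname{supp}}
\newcommand\Leb{\operatorname{Leb}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

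\title{Distorted plane waves and spectral gaps\\ in generic chaotic scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the distorted plane waves of $-h^2\Delta+V$ on $\R^d$, $d\geq2$, when the classical trapped set is hyperbolic. Ingremeau expanded them as convergent sums of Lagrangian states under a pressure condition and a transversality condition on the incoming direction. We remove both conditions for almost every potential, in the sense of prevalence. The expansion then holds in $L^2_{loc}$ to all orders in $h$, uniformly over all directions. The waves are bounded in $L^2_{loc}$ and have a unique semiclassical measure. The main step also shows that almost every such potential has an essential spectral gap of any size smaller than half the classical escape rate, the size predicted by the Jakobson--Naud conjecture.
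\end{abstract}

\section{Introduction}

Fix $d\geq2$ and $R>0$, and let $B_R\subset\R^d$ be the open ball of radius $R$ about the origin. Let $\sV$ be the Fr\'echet space of real smooth functions on $\R^d$ supported in $\overline{B_R}$. The operators studied in this paper are
\[P_h=-h^2\Delta+V(x),\qquad V\in\sV .\]
For $\xi\in\Sp$ put $e_\xi(x)=e^{ix\cdot\xi/h}$. The \emph{distorted plane wave} $E_h^\xi$ is the unique solution of $(P_h-1)E_h^\xi=0$ such that $E_h^\xi-e_\xi$ is outgoing.

Its behaviour as $h\to0$ is governed by the Hamiltonian flow $\Phi^t$ of $p(x,v)=|v|^2+V(x)$ on $\cE=\{p=1\}$. Let $\Gamma^+$ (resp.\ $\Gamma^-$) be the set of points of $\cE$ whose past (resp.\ future) trajectory is bounded, and let $K=\Gamma^+\cap\Gamma^-$ be the trapped set. When $K$ is hyperbolic, let $\cP(s)$ be the topological pressure of $-s$ times the logarithm of the unstable Jacobian.

Ingremeau \cite{Ing17} described $E_h^\xi$ under three assumptions: $K$ is hyperbolic, $\cP(1/2)<0$, and the rays arriving with direction $\xi$ are transverse to the stable manifolds. Our purpose is to show that the last two assumptions are unnecessary for a generic potential.

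\subsubsection*{Hypotheses on the classical dynamics}
\begin{itemize}
\item \emph{Hyperbolicity.} We denote by $\sH$ the set of $V\in\sV$ for which $K$ is a non-empty hyperbolic set without fixed points and $\cP(1)<0$. It is open, by structural stability. The number $-\cP(1)$ is the classical escape rate. By \cite[Theorem 5.6]{BR75} it is positive unless $K$ contains an attractor, which for our volume-preserving flow would be a compact component of $\cE$. The inequality $\cP(1)<0$ is therefore automatic if $\{V\leq1\}$ is connected. It also follows from $\cP(1/2)<0$.

\item \emph{Genericity.} We use the notion of ``almost every'' of Hunt, Sauer and Yorke \cite{HSY92}. A subset of $\sV$ is \emph{shy} if it lies in a Borel set $\mathcal B$ with the following property: there is a random element $W$ of $\sV$, with values in a compact set, such that $\mathbb P(V+W\in\mathcal B)=0$ for every $V\in\sV$. Countable unions of shy sets are shy, and shy sets have empty interior. A property holds for \emph{almost every} $V$ if it fails only on a shy set. The potential never depends on $h$.
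\end{itemize}

\subsubsection*{Statement of the results}

Our main result is Theorem \ref{main}, in section \ref{sec:statement}. For almost every $V\in\sH$ and for every $\xi$, it gives Lagrangian states $u_n$ such that
\[\Big\|\chi\Big(E_h^\xi-\sum_{n<N}u_n\Big)\Big\|_{L^2}\leq Ce^{-cN},\qquad 0\leq N\leq M|\log h|,\]
where $\chi\in C_c^\infty(\R^d)$ and $M$ is arbitrarily large. Here are two consequences.

\begin{theorem}\label{bound}
For almost every $V\in\sH$ and every $\chi\in C_c^\infty(\R^d)$, there are $C,h_0>0$ such that
\[\|\chi E_h^\xi\|_{L^2}\leq C\qquad\text{for all }\xi\in\Sp,\ 0<h<h_0.\]
\end{theorem}

The rays with incoming direction $\xi$ are the trajectories $\rho_{\xi,y}(t)=\Phi^t(y-R\xi,\xi)$, $y\in\xi^\perp$. Transporting along them the measure $dx\,\delta_{v=\xi}$ of the incident wave gives the measure $\mu^\xi$ of \cite{DG14,Ing17}:
\[\int\psi\,d\mu^\xi=2\int_{\xi^\perp}\int_\R\psi(\rho_{\xi,y}(t))\,dt\,dy .\]

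\begin{theorem}\label{measure}
For almost every $V\in\sH$, all the measures $\mu^\xi$ are locally finite, and there is $c>0$ such that for all $\psi\in C_c^\infty(T^*\R^d)$ and $\chi\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:measure}
\langle\Op(\psi)\chi E_h^\xi,\chi E_h^\xi\rangle=\int|\chi|^2\psi\,d\mu^\xi+O(h^c)
\end{equation}
uniformly in $\xi\in\Sp$.
\end{theorem}

The estimate behind these theorems also yields a spectral gap. Let $R_h(z):L^2_{comp}\to L^2_{loc}$ be the meromorphic continuation of $(P_h-z)^{-1}$ from $\Im z>0$. Its poles are the resonances.

\begin{theorem}\label{gap}
For almost every $V\in\sH$ the following holds. Let $0<\gamma<|\cP(1)|/2$ and $\chi\in C_c^\infty(\R^d)$. There are $\delta_0,C>0$ such that, for $h$ small, the region
\begin{equation}\label{strip}
|\Re z-1|\leq\delta_0,\qquad-\gamma h\leq\Im z\leq0
\end{equation}
contains no resonance, and in this region
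\begin{equation}\label{res}
\|\chi R_h(z)\chi\|_{L^2\to L^2}\leq C|\log h|\,h^{-1-C|\Im z|/h}.
\end{equation}
\end{theorem}

\begin{remark}
We also obtain the expansion, the bound and \eqref{eq:measure} for \emph{every} $V\in\sH$ with $\cP(1/2)<0$, for all transversal directions and for almost every direction. On the other hand, we do not treat the exceptional potentials with $\cP(1/2)\geq0$. We work on $\R^d$, the setting of \cite[Theorems 1 and 2]{Ing17}, and not on the more general manifolds allowed in \cite[Theorem 5]{Ing17}.
\end{remark}

\subsubsection*{Idea of proof}

We write $E_h^\xi$ as a plane wave propagated for a long time. Up to time $\epsilon|\log h|$, the mass left in a compact set is controlled by classical escape. For later times we need the propagator itself to decay near $K$.

Using coherent states, we write the truncated propagator at time $T\leq M|\log h|$ as an integral over paths. Taking absolute values gives the bound $e^{T\cP(1/2)}$, up to a power of $h$ and a small exponential loss. We add to $V$ a smooth random function made of bumps at all dyadic scales, and compute the mean square instead. Two paths then interfere only if they visit the same small bumps. At such long times this does not force the paths to coincide. It does force the second path to be assembled from long pieces of the first, possibly reversed, and there are few ways of doing so. The mean square is therefore at most $h^{-2d-1}e^{T(\cP(1)+\epsilon)}$. Since the power of $h$ does not depend on $M$, we can afford the further fixed power needed to make the bound almost sure for all small $h$ simultaneously.

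Transversality is replaced by exponential escape of the incoming rays. A high moment estimate shows that, for almost every potential, this holds in all directions at once.

\subsubsection*{Relation to other works}

Dyatlov and Guillarmou \cite{DG14} obtained $\mu^\xi$ as a semiclassical limit after averaging over directions and energies. Guillarmou and Naud \cite{GN14} treated individual Eisenstein series on hyperbolic quotients under the pressure condition, and \cite{Ing17} extended this to variable curvature and to potentials. The closest later result is due to Ingremeau \cite{Ing21}. It concerns manifolds of non-positive curvature without potential, where transversality is automatic, and it \emph{assumes} a resonance-free strip with a polynomial resolvent bound. We take the long-time propagation from \cite{DG14,Ing17}, and from \cite{Ing21} the idea of combining a gap with $\cP(1)<0$.

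A gap of size $-\cP(1/2)$, when this number is positive, is due to Nonnenmacher and Zworski \cite{NZ09}, following Ikawa's work on obstacles. One always has $-\cP(1/2)\leq|\cP(1)|/2$. Zworski \cite[Conjecture 3]{Zwo17} conjectured that every hyperbolic trapped set gives some gap. In dimension two, such gaps were proved by Bourgain and Dyatlov \cite{BD18}, Vacossin \cite{Vac22} and Tao \cite{Tao24}. In higher dimensions, the results known to us concern real or complex hyperbolic quotients with restrictions on the limit set \cite{DZa16,Coh25,Tao24,Cun26}. The size $|\cP(1)|/2$ was conjectured for hyperbolic surfaces by Jakobson and Naud \cite{JN12}; see \cite[\S8.2]{Non11} and \cite{FW17} for general and generic versions. Theorem \ref{gap} gives a gap of this size for almost every potential, in every dimension. It says nothing about surfaces of constant curvature.

The value $|\cP(1)|/2$ comes from the ``diagonal approximation'' of the physics literature. Faure and Weich \cite{FW17} justified it up to twice the Ehrenfest time for open expanding maps. Tsujii \cite{Tsu18} used prevalent perturbations to improve spectral bounds for expanding semiflows. Random bumps were used to decorrelate phases by Ingremeau and Vogel \cite{IV23} and by Moy \cite{Moy26}, with $h$-dependent perturbations and for times at which different orbits can be separated. The new point here is Lemma \ref{partners}, which replaces separation of orbits by counting and holds for all logarithmic times. Lemma \ref{volume} is a variant of the volume lemma of \cite{BR75}, and \eqref{disp} is a version of the hyperbolic dispersion estimate of \cite{Ana08,NZ09}. We prove both because we need them uniformly in $V$.

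\subsubsection*{Organisation of the paper}

Section \ref{sec:classical} contains the classical dynamics. In section \ref{sec:GE} we state the decay estimate for the propagator (Theorem \ref{decay}) and the main theorem. The decay estimate is proved in section \ref{sec:tools}. Theorems \ref{bound}, \ref{gap} and \ref{main} are proved in section \ref{sec:proof}, and Theorem \ref{measure} in section \ref{sec:SC}.

\section{Propagation of Lagrangian manifolds}\label{sec:classical}

\subsection{General assumptions}

A trajectory in $\cE$ with $|x|\geq R$ and $x\cdot v\geq0$ goes to infinity along a straight line, and similarly in the past. Hence $K\subset\{|x|<R\}$, and a ray which has left $\overline{B_R}$ never returns. We add a subscript $V$ to $\Phi^t$, $\cE$, etc.\ when the potential varies.

Hyperbolicity means that there is a continuous invariant splitting $T_\sigma\cE=\R H_p\oplus E^+_\sigma\oplus E^-_\sigma$, $\sigma\in K$, with $\|d\Phi^{\mp t}|_{E^\pm}\|\leq Ce^{-\lambda t}$ for $t\geq0$ and some $\lambda>0$. The spaces $E^\pm$ are isotropic of dimension $d-1$, and their sum is symplectic. Its symplectic orthogonal $E^0$ is an invariant plane containing $H_p$. If $Y$ is a continuous section of $E^0$ with $dp(Y)=1$, then $d\Phi^tY=Y+c_tH_p$, where $c_t$ is an additive cocycle, so that $c_t=O(t)$. With $E'=E^-\oplus E^0$ we thus have
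\begin{equation}\label{split}
\R^{2d}=E^+_\sigma\oplus E'_\sigma,\qquad\|d\Phi^{-t}|_{E^+}\|\leq Ce^{-\lambda t},\qquad\|d\Phi^t|_{E'}\|\leq Ct\quad(t\geq1).
\end{equation}

Let $J_t(\sigma)=|\det d\Phi^t|_{E^+_\sigma}|$. Let $Z_t(\delta,s)$ be the supremum of $\sum_{\sigma\in\mathcal S}J_t(\sigma)^{-s}$ over the $(\delta,t)$-separated sets $\mathcal S\subset K$. The pressure is
\[\cP(s)=\sup_{\delta>0}\ \limsup_{t\to\infty}\ t^{-1}\log Z_t(\delta,s).\]

Following \cite[Hypothesis 4]{Ing17}, we call $\xi$ \emph{transversal} if the immersed Lagrangian manifold $\{\rho_{\xi,y}(t)\}$ is transverse in $\cE$ to every local stable manifold $W^-_{loc}(\sigma)$, $\sigma\in K$. We shall only need a weaker condition. Put
\[m_\xi(t)=\Leb\{y\in\xi^\perp:\ \rho_{\xi,y}(t)\in\{|x|\leq R\}\},\]
a bounded function which is non-increasing for $t\geq R/2$.

\begin{hyp}[Exponential escape]\label{escape}
There are $C,\beta>0$ such that $m_\xi(t)\leq Ce^{-\beta t}$ for all $t\geq0$.
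\end{hyp}

Since the motion outside $B_R$ is free, the same bound then holds, with another $C$, when $\{|x|\leq R\}$ is replaced by any larger ball.

\subsection{Statement of the result}

\begin{theorem}\label{classical}
\begin{enumerate}
\item[(i)] If $V\in\sH$, Hypothesis \ref{escape} holds for every transversal $\xi$.
\item[(ii)] If $V\in\sH$, it holds for almost every $\xi$.
\item[(iii)] For almost every $V\in\sH$, it holds for all $\xi$, with constants independent of $\xi$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{local}
We shall check genericity locally. Let $\cN\subset\sV$ be open, and let $W$ be random with values in a compact set $\cF_0$. Suppose that a Borel property holds almost surely for $V+W$ whenever $V+\cF_0\subset\cN$. Then it holds for almost every element of the open set $\cN'=\{V:V+\cF_0-\cF_0\subset\cN\}$. Indeed, if $V+\cF_0$ meets $\cN'$, then $V+\cF_0\subset\cN$. Such local statements can be glued because $\sV$ is second countable, so that any family of open sets has a countable subfamily with the same union.
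\end{remark}

\subsection{Symbolic description near the trapped set}\label{sec:coding}

Fix $V_0\in\sH$. In this subsection $K$, $E^+$, $E'$, $J_t$ and $\cP$ refer to $V_0$. Take a large $t_0\geq1$ and put $f_0=\Phi_{V_0}^{t_0}$. \emph{The letter $\kappa$ denotes constants of the form $C_0t_0^{C_0}$, where $C_0$ depends only on $V_0$} and may change from line to line. Thus $t_0^{-1}\log\kappa\to0$ as $t_0\to\infty$. Other constants may depend on $t_0$ and on the following choices, which are made in order.

\paragraph{Cones.} For $\sigma\in K$, let $u^+_\sigma$ be the component of $u\in\R^{2d}$ along $E^+_\sigma$ in \eqref{split}, and let $\mathcal C_\sigma=\{u:|u-u_\sigma^+|\leq|u_\sigma^+|\}$. For $t_0$ large, $df_0(\sigma)$ maps $\mathcal C_\sigma\setminus0$ into the interior of $\mathcal C_{f_0(\sigma)}$. By compactness there is $\varepsilon_1>0$ such that, if $\sigma,\sigma'\in K$, $|\sigma'-f_0(\sigma)|\leq\varepsilon_1$ and $\|S-df_0(\sigma)\|\leq\varepsilon_1$, then:
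\begin{enumerate}
\item[(C1)] $S$ maps $\mathcal C_\sigma\setminus0$ into $\mathcal C_{\sigma'}\setminus0$;
\item[(C2)] when $u$ ranges over a $(d-1)$-plane contained in $\mathcal C_\sigma$, the map $u^+_\sigma\mapsto(Su)^+_{\sigma'}$ has Jacobian at least $J_{t_0}(\sigma)/2$;
\item[(C3)] $I+SS^T$ lies between $1/2$ and $2$ times $I+df_0(\sigma)df_0(\sigma)^T$.
\end{enumerate}

\paragraph{Cubes.} Tile $\R^{2d}$ by a grid of half-open cubes of side $\delta$. Let $(Q_a)_{a\in\mathcal A}$ be those whose closure meets $K$; they cover a neighbourhood of $K$. Pick $\sigma_a\in\overline{Q_a}\cap K$, and put $S_a=df_0(\sigma_a)$ and $J_a=J_{t_0}(\sigma_a)$. We take $\delta$ so small that:
\begin{itemize}
\item $\|df_0-S_a\|\leq\varepsilon_1/2$ on $Q_a$;
\item $|\sigma_b-f_0(\sigma_a)|\leq\varepsilon_1$ whenever $\operatorname{dist}(f_0(Q_a),Q_b)\leq\delta$;
\item if $\sigma,\sigma'\in K$ and $|\sigma-\sigma'|\leq10d\delta$, then $J_{t_0}(\sigma)\leq2J_{t_0}(\sigma')$, and $|u-u^+_\sigma|\leq|u_\sigma^+|/2$ for $u\in E^+_{\sigma'}$.
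\end{itemize}

\paragraph{Chains.} Take $0<\eta<\delta$ so small that $\cU=\{\operatorname{dist}(\cdot,K)<\eta\}$ is covered by the $Q_a$. A \emph{chain} is a sequence $\rho_0,\dots,\rho_N$ in $\cU$ with $|\rho_{k+1}-f_0(\rho_k)|\leq\eta$. Its \emph{itinerary} is the word $w\in\mathcal A^{N+1}$ defined by $\rho_k\in Q_{w_k}$. Let $\cW_N$ be the set of these itineraries, and put $J_w=\prod_{k<N}J_{w_k}$.

\begin{lemma}\label{words}
If $\eta$ is small enough, then for $s\in\{1/2,1\}$ and all $N$,
\[\sum_{w\in\cW_N}J_w^{-s}\leq C\kappa^Ne^{Nt_0\cP(s)}.\]
\end{lemma}

\begin{proof}
The left side is submultiplicative in $N$. It is therefore enough to prove the bound with $C=1$ for one value $N\geq1$. Choose $N$ such that $Z_{Nt_0}(\delta,s)\leq e^{N+Nt_0\cP(s)}$ for both values of $s$, and let $\mathcal S\subset K$ be a maximal $(\delta,Nt_0)$-separated set. If $\eta$ is small, a chain $\rho_0,\dots,\rho_N$ stays within $\delta$ of an orbit in $K$. Hence $|\rho_k-f_0^k(\sigma)|\leq2\delta$ for some $\sigma\in\mathcal S$ and all $k\leq N$. Each $\sigma$ accounts for at most $5^{2d(N+1)}$ words, and these satisfy $J_w\geq2^{-N}J_{Nt_0}(\sigma)$. We conclude by summing over $\sigma$.
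\end{proof}

\paragraph{Nearby potentials.} Decreasing $\eta$ if necessary, we choose a ball $\cN\subset\sV$ about $V_0$, open for the $C^2$ norm, and constants $c_0,T_1>0$ such that for $V\in\cN$ and $f=\Phi_V^{t_0}$:
\begin{enumerate}
\item[(N1)] $|f-f_0|\leq\eta/2$ and $\|df-S_a\|\leq\varepsilon_1$ on each $Q_a$;
\item[(N2)] trajectories starting in $\cU$ satisfy $\max_{[0,t_0]}|x(t)|\leq R-c_0$ and $\max_{[0,1/2]}|v(t)|\geq c_0$;
\item[(N3)] a point of $\cE_V$ which stays in $\{|x|\leq R\}$ for $|t|\leq T_1$ lies within $\eta/3$ of $K$.
\end{enumerate}
Here (N2) uses the absence of fixed points. For (N3), note that if $V\to V_0$ and $T_1\to\infty$, any limit of such points belongs to $K$.

An \emph{$a$-disc} is a $(d-1)$-dimensional $C^1$ submanifold $D$ such that $\rho-\rho'\in\mathcal C_{\sigma_a}$ for all $\rho,\rho'\in D$.

\begin{lemma}\label{volume}
Let $V\in\cN$, $w\in\cW_N$, and let $z_0,\dots,z_{N-1}\in\R^{2d}$ be arbitrary. Let $Y$ be the set of $\rho_0$ such that the sequence $\rho_{k+1}=f(\rho_k)+z_k$ satisfies $\rho_k\in Q_{w_k}$ for $0\leq k\leq N$. Then the volume of $Y$, and the area of $Y\cap D$ for any $w_0$-disc $D$, are at most $C2^NJ_w^{-1}$.
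\end{lemma}

\begin{proof}
Take two distinct points of $Y\cap D$. Since the cubes are convex, $\rho_{k+1}-\rho'_{k+1}=S(\rho_k-\rho_k')$, where $S$ is an average of $df$ over a segment in $Q_{w_k}$. By (C1) and (N1), $\rho_k-\rho_k'\in\mathcal C_{\sigma_{w_k}}\setminus0$ for all $k$. So the map $\rho_0\mapsto(\rho_N)^+_{\sigma_{w_N}}$ is injective on $Y\cap D$. Its image is bounded, and by (C2) its Jacobian is at least $c2^{-N}J_w$. This bounds the area. Slicing $Y$ by planes parallel to $E^+_{\sigma_{w_0}}$ bounds the volume.
\end{proof}

\subsection{Proof of Theorem \ref{classical}}

Take $t_0$ large. Since $\cP(1)<0$, Lemmas \ref{words} and \ref{volume} give $\beta>0$ such that, for $V\in\cN$ and any $a$-disc $D$,
\begin{equation}\label{discescape}
\operatorname{Area}\{\rho\in D\cap Q_a:\ \Phi_V^s(\rho)\in\cU\text{ for }0\leq s\leq t\}\leq Ce^{-\beta t}.
\end{equation}

\subsubsection{Transversal directions}
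Let $V=V_0$. By compactness it suffices to bound the contribution to $m_\xi$ of a neighbourhood of a point $y_0$ whose ray is trapped. Since $K$ is locally maximal, this ray eventually lies on some $W^-_{loc}(\sigma)$. By transversality and the inclination lemma, the tangent plane at $y_0$ to $\{\rho_{\xi,y}(t):y\in\xi^\perp\}$ approaches the unstable space along the orbit of $\sigma$ as $t\to\infty$ (see \cite{FH19} for both facts). So for a large fixed $t$, the image of a small neighbourhood of $y_0$ is an $a$-disc for every cube $Q_a$ that it meets. Now (N3) and \eqref{discescape} give (i).

\subsubsection{Almost every direction}
We may assume $\delta$ and $\cN$ so small that $\cE_V\cap Q_a$ lies in a graph of small slope over a ball of $T_{\sigma_a}\cE_{V_0}$. The slices of this graph over the planes parallel to $E^+_{\sigma_a}$ are $a$-discs. Let $\mathcal T_V(t)$ be the set of points of $\cE_V$ which stay in $\{|x|\leq R\}$ during $[0,t]$. By \eqref{discescape}, (N3) and the invariance of the Liouville measure,
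\begin{equation}\label{liouville}
\operatorname{Liouville}(\mathcal T_V(t))=O(e^{-\beta t})\qquad\text{for every }V\in\cN.
\end{equation}
The map $(\xi,y,t)\mapsto\rho_{\xi,y}(t)$ is injective, and in these coordinates the Liouville measure is a constant multiple of $d\xi\,dy\,dt$. Hence $\int m_\xi(t)\,d\xi=O(e^{-\beta t})$, and $\int_0^\infty e^{\beta t/2}m_\xi(t)\,dt<\infty$ for almost every $\xi$. Since $m_\xi$ is eventually monotone, (ii) follows.

\subsubsection{All directions for almost every potential}
We claim that each triple $(V_0,\xi_0,y_0)$, with $V_0\in\sH$ and $y_0\in\xi_0^\perp$, has a neighbourhood $\cN'\times\mathcal R$ with the following property. For almost every $V\in\cN'$, the contribution to $m_\xi(t)$ of the rays $(\xi,y)\in\mathcal R$ decays exponentially, uniformly in $\xi$. This implies (iii): countably many such neighbourhoods cover all triples, and for a fixed $V$ finitely many of them cover the compact set of rays with $|y|\leq R$.

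The claim is clear if the ray $(\xi_0,y_0)$ escapes. Otherwise it enters $B_R$ transversally at a point $x_0$. We may assume that $\xi_0=(0,\dots,0,1)$; note that $\xi_0\cdot x_0<0$. Let $\lambda_1$ be a Lipschitz constant for the Hamiltonian vector fields of all $V\in\cN$, and fix an integer $q>4d\lambda_1/\beta$.

\emph{Step 1: perturbations near the entry point.} Write $x=x_0+\epsilon X$, with $X=(X',X_d)$, and rescale time by $\epsilon$. The flow becomes that of the potential $V(x_0+\epsilon X)$. For $V=V_0$ this potential tends to $0$ in $C^\infty_{loc}$ as $\epsilon\to0$. Put
\[\Sigma_s=[-2\varrho,2\varrho]^{d-1}\times\{s\},\qquad\mathcal O=\bigcup_{1\leq s\leq2}\Sigma_s,\qquad R'=\min_{\mathcal O}|x|.\]
We fix $\varrho>0$ so that $|(X',0)\cdot x_0|\leq|\xi_0\cdot x_0|/4$ on these sets. We have $|x|^2=R^2+2\epsilon X\cdot x_0+O(\epsilon^2)$. So for $\epsilon$ small, $\Sigma_{-1}$ lies outside $\overline{B_R}$, while $\mathcal O\subset B_R$ and $\Sigma_3\subset B_{R'}$.

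Let $\mathcal R$ consist of the rays which cross $\Sigma_{-1}$ at $X'=Y\in[-\varrho,\varrho]^{d-1}$, with direction $\xi$ in a small compact neighbourhood of $\xi_0$. We count time from this crossing, which is a bounded shift. For $V$ close to $V_0$, let $\Psi_V(\xi,Y)=(X',v')\in\R^{2d-2}$ be the coordinates of the ray when it first reaches $\Sigma_3$.

Take $\chi_1\in C_c^\infty((-2\varrho,2\varrho)^{d-1})$ equal to $1$ near $[-\varrho,\varrho]^{d-1}$. Let $\cF$ be the finite-dimensional space of the functions
\[W=\chi_1(X')\big(\alpha_0(X_d)F_0(X')+\alpha_1(X_d)F_1(X')\big),\]
where $F_0,F_1$ are polynomials of degree at most $q$, and $\alpha_0,\alpha_1\in C_c^\infty((1,2))$ are fixed as follows. At the zero potential and $\xi=\xi_0$, the derivative of $\Psi$ in the direction $W$ is
\[-\frac12\Big(\int(3-X_d)\nabla_{X'}W(Y,X_d)\,dX_d,\ \int\nabla_{X'}W(Y,X_d)\,dX_d\Big).\]
We choose $\alpha_0,\alpha_1$ so that this equals $(\nabla F_0(Y),\nabla F_1(Y))$. On a line $Y=(s,Y'')$, with $Y''\in\R^{d-2}$ fixed, this can be any $\R^{2d-2}$-valued polynomial in $s$ of degree less than $q$. Indeed, the gradient of $\int_0^{X_1}G_1+\sum_{k=2}^{d-1}(X_k-Y_k)G_k(X_1)$ on the line is $(G_1,\dots,G_{d-1})(s)$.

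\emph{Step 2: joint densities.} We use divided differences, as is done for moments of random zero sets \cite{AL21}. For $s_1,\dots,s_q\in[-\varrho,\varrho]$, consider the divided differences
\[\big(\Psi[s_1],\Psi[s_1,s_2],\dots,\Psi[s_1,\dots,s_q]\big)\in\R^{(2d-2)q}\]
of the function $s\mapsto\Psi_{V+W}(\xi,(s,Y''))$. They are averages of derivatives of this function, hence are smooth in all the parameters, also when nodes coincide. By Step 1, at the zero potential and $\xi=\xi_0$ their differential in $W\in\cF$ is onto, for all nodes and all $Y''$. This is an open condition. It persists if we take $\epsilon$ small, and then shrink the range of $\xi$ and replace $\cN$ by a smaller open neighbourhood of $V_0$ in $\sV$. Since $V_0$ and $\nabla V_0$ vanish on $\partial B_R$, we may also assume that
\begin{equation}\label{convex}
\frac{d^2}{dt^2}|x|^2=8|v|^2-4x\cdot\nabla V\geq1\quad\text{on }\cE_V\cap\{|x|\geq R'\},\ V\in\cN.
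\end{equation}

Let $W$ be uniformly distributed in a closed ball $\cF_0\subset\cF$ such that $V_0+\cF_0-\cF_0\subset\cN$. Fix $V$ with $V+\cF_0\subset\cN$. By the submersion property and compactness, the law of the divided differences has a density which is bounded uniformly in the parameters. Passing to the values at distinct nodes is a triangular linear map. So for any Borel set $\mathcal Z\subset\R^{2d-2}$,
\begin{equation}\label{joint}
\mathbb P\big(\Psi_{V+W}(\xi,(s_i,Y''))\in\mathcal Z\text{ for all }i\big)\leq C\Leb(\mathcal Z)^q\prod_{i<j}|s_i-s_j|^{-(2d-2)}.
\end{equation}

\emph{Step 3: moments.} Let $\mathcal Z_t$ be the set of coordinates $(X',v')$ of the points of $\mathcal T_V(t)$ over $\Sigma_3$ with $|v'|\leq1/2$ and $v_d>0$. This set does not depend on $W$. The flow is transverse to this section, so \eqref{liouville} gives $\Leb(\mathcal Z_t)=O(e^{-\beta t})$.

After crossing $\Sigma_3$, a ray of $V+W$ follows the flow of $V$ until it reaches $\{|x|=R'\}$. By \eqref{convex} it then leaves $\overline{B_{R+1}}$ for good within a bounded time. So there is $C_1$ such that a ray of $V+W$ which lies over $\overline{B_{R+1}}$ at a large time $t$ has $\Psi_{V+W}\in\mathcal Z_{t-C_1}$.

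Fix $(\xi,Y'')$ and $\beta'>0$, and let $\mathfrak m$ be the measure of $\{s:\Psi_{V+W}(\xi,(s,Y''))\in\mathcal Z_{t-C_1}\}$. If $\mathfrak m\geq e^{-\beta't}$, the $q$-tuples of points of this set with mutual distances at least $e^{-\beta't}/4q$ have measure at least $(e^{-\beta't}/2)^q$. By Fubini's theorem and \eqref{joint},
\[\mathbb P(\mathfrak m\geq e^{-\beta't})\leq Ce^{(q+dq^2)\beta't-q\beta t}\leq Ce^{-q\beta t/2},\]
provided $\beta'$ is small.

For each integer $t$, take a $ce^{-\lambda_1t}$-dense set of parameters $(\xi,Y'')$ with $O(e^{(2d-3)\lambda_1t})$ elements. By the choice of $q$ and the Borel--Cantelli lemma, almost surely $\mathfrak m<e^{-\beta't}$ on this set for all large $t$. Suppose that a ray with parameters $(\xi,s,Y'')$ lies over $\overline{B_R}$ at time $t$. If $c$ is small, the ray with the same $s$ and the nearest point of our set lies over $\overline{B_{R+1}}$. Integrating in $Y''$, we find that almost surely the contribution of $\mathcal R$ to $m_\xi(t)$ is $O(e^{-\beta't})$, uniformly in $\xi$. The supremum in $\xi$ of this contribution is upper semicontinuous in the potential, so the property is Borel. Remark \ref{local} proves the claim. \qed

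\section{Generalized eigenfunctions}\label{sec:GE}

\subsection{Refresher on semiclassical analysis}

Norms are $L^2$ norms or $L^2$ operator norms. We write $\Op$ for the Weyl quantization, $\Psi^{comp}$ for the compactly microlocalized pseudodifferential operators with compactly supported kernel, and $\WF$ for the wave front set. We use the calculus, the elliptic estimate and Egorov's theorem as in \cite{Zwo12} and \cite[Appendix E]{DZw19}. Put
\[U(t)=e^{-itP_h/h},\qquad\tilde U(t)=e^{it/h}U(t).\]

For $\psi\in C_c^\infty(T^*\R^d)$, each derivative of $\psi_t=\psi\circ\Phi^t$ grows at most exponentially in $t$, and $\|U(-t)\Op(\psi)U(t)-\Op(\psi_t)\|\leq Che^{\lambda_2t}$ for $t\geq0$, where $\lambda_2$ depends only on $V$ \cite{BoR02}. Conjugating by $e_\xi$ replaces the symbol $\psi_t$ by $\psi_t(x,\xi+v)$. Taylor's formula at $v=0$ then gives, after increasing $\lambda_2$,
\begin{equation}\label{egorov}
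\big\|U(-t)\Op(\psi)U(t)(be_\xi)-\psi_t(\cdot,\xi)\,be_\xi\big\|\leq Che^{\lambda_2t}\|b\|_{H^1}.
\end{equation}

For $\rho=(x,v)$, define
\[(\mathcal D_\rho\phi)(x')=h^{-d/4}e^{iv\cdot(x'-x)/h}\phi\Big(\frac{x'-x}{\sqrt h}\Big),\qquad\phi_0(y)=\pi^{-d/4}e^{-|y|^2/2},\qquad\varphi_\rho=\mathcal D_\rho\phi_0.\]
The coherent states $\varphi_\rho$ satisfy $|\langle\varphi_\rho,\varphi_{\rho'}\rangle|=e^{-|\rho-\rho'|^2/4h}$. The anti-Wick quantization of $\zeta\in C_c^\infty(T^*\R^d;[0,1])$ is
\begin{equation}\label{wick}
\Pi=(2\pi h)^{-d}\int\zeta(\rho)\,|\varphi_\rho\rangle\langle\varphi_\rho|\,d\rho.
\end{equation}
We have $0\leq\Pi\leq1$. Modulo $O(h^\infty)$, $\Pi$ belongs to $\Psi^{comp}$, its wave front set lies in $\supp\zeta$, and it is microlocally the identity in the interior of $\{\zeta=1\}$.

\subsection{Assumption on the propagator}

Put $L=3d+3$.

\begin{hyp}[Decay at rate $\gamma>0$]\label{D}
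There are $t_0>0$ and $\zeta\in C_c^\infty(T^*\R^d;[0,1])$, equal to $1$ near $K$, such that for every $M>0$ and all $h$ small enough,
\begin{equation}\label{eq:D}
\|(U(t_0)\Pi)^N\|\leq h^{-L}e^{-\gamma Nt_0},\qquad0\leq N\leq M|\log h|.
\end{equation}
\end{hyp}

\begin{theorem}\label{decay}
\begin{enumerate}
\item[(i)] Every $V\in\sH$ satisfies Hypothesis \ref{D} for all $0<\gamma<-\cP(1/2)$.
\item[(ii)] Almost every $V\in\sH$ satisfies Hypothesis \ref{D} for all $0<\gamma<|\cP(1)|/2$.
\end{enumerate}
\end{theorem}

Part (i) is a form of the main estimate of \cite{NZ09}, and will be recovered on the way to (ii).

\subsection{Statement of the results concerning distorted plane waves}\label{sec:statement}

Let $\Lambda_\xi=\{(x,\xi):|x|>R\}$.

\begin{theorem}\label{main}
Suppose that $V$ satisfies Hypothesis \ref{D} for some $\gamma>0$, and that $\xi$ satisfies Hypothesis \ref{escape}. Let $\chi\in C_c^\infty(\R^d)$. There are $C,c>0$ and a classical symbol $a_h(x)$, compactly supported in $\{|x|>R\}$, such that the Lagrangian states
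\[u_n=\tilde U(n)(a_he_\xi),\qquad n\geq0,\]
associated with the manifolds $\Phi^n(\Lambda_\xi)$, have the following property. For every $M>0$ there is $h_M>0$ such that, for $h<h_M$ and $0\leq N\leq M|\log h|$,
\begin{equation}\label{expansion}
\Big\|\chi\Big(E_h^\xi-\sum_{n<N}u_n\Big)\Big\|\leq Ce^{-cN},\qquad\|\chi u_N\|\leq Ce^{-cN}.
\end{equation}
The constants depend on $\xi$ only through those of Hypothesis \ref{escape}, and $c$ does not depend on $\chi$.

In particular, \eqref{expansion} holds
\begin{enumerate}
\item[(a)] for almost every $V\in\sH$, uniformly in $\xi\in\Sp$;
\item[(b)] for every $V\in\sH$ with $\cP(1/2)<0$, for all transversal $\xi$ and for almost every $\xi$.
\end{enumerate}
\end{theorem}

Statements (a) and (b) follow from the first part by Theorems \ref{classical} and \ref{decay}. Taking $N=0$ gives Theorem \ref{bound}. Taking $N=\lceil r|\log h|/c\rceil$ gives a remainder $O(h^r)$, for any $r$.

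\begin{remark}
In \cite[Theorem 5]{Ing17}, the propagated states are cut near $K$ into WKB pieces without caustics, whose $C^\ell$ norms are summable. That refinement relies on transversality and on $\cP(1/2)<0$, and we do not claim it. The states $u_n$ may have caustics, and \eqref{expansion} is an $L^2$ estimate, valid on every compact set.
\end{remark}

\section{Tools: decay of the truncated propagator}\label{sec:tools}

This section proves Theorem \ref{decay}. Fix $V_0\in\sH$ and use the notation of section \ref{sec:coding}. Take $\zeta\in C_c^\infty(\cU;[0,1])$ equal to $1$ within distance $\eta/2$ of $K$. By (N3), $\zeta=1$ near $K_V$ for all $V\in\cN$. Put $\cM_V=U_V(t_0)\Pi$.

Throughout, $M$ is fixed and $N\leq M|\log h|$. Until section \ref{sec:as}, the estimates are uniform for $V$ in any subset of $\cN$ which is bounded in $\sV$, and $\Phi^t$ and $f$ refer to $V$.

\subsection{Propagation of coherent states}

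Take $\chi_2\in C_c^\infty((-2,2)^d;[0,1])$ equal to $1$ on $[-1,1]^d$, and define the bumps
\[W_{n,j}(x)=2^{-n^2}\chi_2(2^nx-j),\qquad j\in\mathcal J_n:=\{j\in\mathbb Z^d:\supp W_{n,j}\subset B_R\}.\]
For a given $h$ we use the single scale
\[n=\lfloor|\log h|^{1/3}\rfloor,\qquad r=2^{-n}.\]
Then $2^{-n^2}r=h^{o(1)}$, $\#\mathcal J_n=h^{-o(1)}$ and $|\log h|=r^{-o(1)}$. For $\theta\in[-1,1]^{\mathcal J_n}$ put $W_\theta=\sum_j\theta_jW_{n,j}$. These functions form a bounded set of $\sV$. Finally, with a large constant $C_d$ depending only on $d$, put
\[\Sigma_a=(I+S_aS_a^T)^{1/2},\qquad G_a(z)=C_d(\det\Sigma_a)^{-1/2}\langle\Sigma_a^{-1}z\rangle^{-2d-1}.\]
By \eqref{split}, $\det\Sigma_a\leq2^d\max_k\|\wedge^kS_a\|\leq\kappa J_a$. Hence
\begin{equation}\label{massG}
\int_{\R^{2d}}G_a(z)\,dz\leq\kappa J_a^{1/2}.
\end{equation}

\begin{lemma}\label{kernel}
Let $\rho\in Q_a$, $\Phi^t(\rho)=(x(t),v(t))$, and $\rho'=f(\rho)+\sqrt h\,z$. Then
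\[\langle U_{V+h^{3/4}W_\theta}(t_0)\varphi_\rho,\varphi_{\rho'}\rangle=\exp\Big(-ih^{-1/4}\int_0^{t_0}W_\theta(x(t))\,dt\Big)\,\mathsf b_\theta(\rho,\rho').\]
For each $l\geq0$ and $h$ small, $|\partial_{\theta_j}^l\mathsf b_\theta|\leq G_a(z)$ for all $j$. Moreover $|\mathsf b_\theta|=O(h^\infty)G_a(z)$ when $|z|\geq h^{-1/6}$.
\end{lemma}

\begin{proof}
We use the usual moving frame (see \cite{CR97}). Substitution in the Schr\"odinger equation shows that
\[U_{V+h^{3/4}W_\theta}(t)\varphi_\rho=\exp\Big(\frac ih\int_0^t\big(|v|^2-V(x)-h^{3/4}W_\theta(x)\big)\,ds\Big)\mathcal D_{\Phi^t(\rho)}\phi(t),\]
where $i\partial_t\phi=(-\Delta_y+\mathsf V)\phi$, $\phi(0)=\phi_0$ and, with $x=x(t)$,
\[\mathsf V(t,y)=\frac{V(x+\sqrt hy)-V(x)-\sqrt h\,\nabla V(x)\cdot y}{h}+\frac{W_\theta(x+\sqrt hy)-W_\theta(x)}{h^{1/4}}.\]
The potential $\mathsf V$ is real, $|\nabla_y\mathsf V|\leq C\langle y\rangle$, and its higher derivatives are bounded. Commuting the equation with $y^\alpha\partial^{\alpha'}$ and using Gronwall's lemma, we see that for $t\leq t_0$ its propagator is uniformly bounded for each norm $\sum_{|\alpha|+|\alpha'|\leq k}\|y^\alpha\partial^{\alpha'}\phi\|$.

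The functions $\mathsf V-\frac12V''(x(t))y\cdot y$ and $\partial_{\theta_j}\mathsf V$ are $O(h^{1/4}\langle y\rangle^3)$ with all their $y$-derivatives, and $\mathsf V$ is affine in $\theta$. By Duhamel's formula, we have in the Schwartz space
\[\phi=\phi^{\rm quad}+O(h^{1/4}),\qquad\partial^l_{\theta_j}\phi=O(h^{1/4})\quad(l\geq1),\]
where $\phi^{\rm quad}$ solves the equation with potential $\frac12V''(x(t))y\cdot y$.

Write $z=(z_x,z_v)$. Up to a unimodular factor independent of $\theta$,
\[\mathsf b_\theta=\int\phi(t_0,y)e^{-iz_v\cdot y}\phi_0(y-z_x)\,dy.\]
For each $k$, this integral is bounded by $\langle z\rangle^{-k}$ times a Schwartz seminorm of $\phi(t_0)$. This gives the last assertion and the case $l\geq1$. It also shows that $\phi-\phi^{\rm quad}$ contributes at most $G_a/2$ for $h$ small. The Wigner function of $\phi^{\rm quad}(t_0)$ is that of $\phi_0$ transported by $S=df(\rho)$. So the contribution of $\phi^{\rm quad}$ has modulus
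\[\det\Big(\frac{I+SS^T}2\Big)^{-1/4}\exp\Big(-\frac12(I+SS^T)^{-1}z\cdot z\Big).\]
By (C3) this is at most $G_a(z)/2$.
\end{proof}

\subsection{Hyperbolic dispersion estimate}

Write $\br=(\rho_0,\dots,\rho_N)\in\cU^{N+1}$ and $d\br=\prod_{k=0}^N(2\pi h)^{-d}d\rho_k$. Put $\cM_\theta=\cM_{V+h^{3/4}W_\theta}$. We have $\|\cM_\theta^{N+1}\|=\|\Pi\cM_\theta^N\|$, and \eqref{wick} and Lemma \ref{kernel} give
\begin{equation}\label{path}
\Pi\cM_\theta^N=\int_{\cU^{N+1}}\mathsf a_\theta(\br)\,|\varphi_{\rho_N}\rangle\langle\varphi_{\rho_0}|\,d\br,
\end{equation}
where
\[\mathsf a_\theta(\br)=e^{-ih^{-1/4}\sum_j\theta_j\ell_j(\br)}\prod_{k\leq N}\zeta(\rho_k)\prod_{k<N}\mathsf b_\theta(\rho_k,\rho_{k+1}),\qquad\ell_j(\br)=\sum_{k<N}\int_0^{t_0}W_{n,j}(\Phi^t(\rho_k))\,dt.\]
Here $W_{n,j}$ is viewed as a function on phase space. We dominate the integrand by the measure
\[d\nu=\mathsf G(\br)\,d\br,\qquad\mathsf G(\br)=\prod_{k<N}G_{w_k}\Big(\frac{\rho_{k+1}-f(\rho_k)}{\sqrt h}\Big),\qquad\rho_k\in Q_{w_k}.\]
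By \eqref{massG}, the total mass of $\nu$ is at most $C^{N+1}h^{-d}$, which is bounded by a power of $h$.

Call $\br$ \emph{regular} if $|\rho_{k+1}-f(\rho_k)|\leq h^{1/3}$ for all $k$. By Lemma \ref{kernel}, the other paths contribute $O(h^\infty)$ to \eqref{path}. By (N1), the itinerary of a regular path belongs to $\cW_N$.

For $w\in\cW_N$, let $\nu_w$ be the $\nu$-measure of $\{\br:\rho_k\in Q_{w_k}\text{ for all }k\}$. Use the variables $\rho_0$ and $z_k=(\rho_{k+1}-f(\rho_k))/\sqrt h$. Integrating first in $\rho_0$ by Lemma \ref{volume}, then in the $z_k$ by \eqref{massG}, we obtain
\begin{equation}\label{disp}
\nu_w\leq Ch^{-d}\,2^NJ_w^{-1}\prod_{k<N}\kappa J_{w_k}^{1/2}\leq Ch^{-d}\kappa^NJ_w^{-1/2}.
\end{equation}
Take $V=V_0$ and $\theta=0$, and sum over $w$ by Lemma \ref{words}. This gives
\[\|\cM_{V_0}^{N+1}\|\leq Ch^{-d}\kappa^Ne^{Nt_0\cP(1/2)}+O(h^\infty),\]
and Theorem \ref{decay}(i) follows by taking $t_0$ large.

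\subsection{Pairs of interfering paths}

Call two regular paths $\br,\br'$ \emph{partners} if
\[|\rho_0-\rho_0'|\leq h^{1/3}\qquad\text{and}\qquad|\ell_j(\br)-\ell_j(\br')|\leq h^{1/8}\quad\text{for all }j\in\mathcal J_n.\]

\begin{lemma}\label{partners}
For $h$ small and $1\leq N\leq M|\log h|$, the partners of a given regular path have at most $h^{-1}\kappa^N$ distinct itineraries.
\end{lemma}

\begin{proof}
Let $\br'$ be a partner of $\br$. Write $\Phi^t(\rho_k)=(x_k(t),v_k(t))$ and $\Phi^t(\rho'_k)=(x'_k(t),v'_k(t))$, for $k<N$ and $0\leq t\leq t_0$. The energies of all these arcs agree up to $O(Nh^{1/3})=O(r)$.

\emph{Step 1: positions.} Consider a point $x'=x_k'(t)$, and choose $j\in\mathbb Z^d$ with $|2^nx'-j|_\infty\leq1/2$. By (N2), $j\in\mathcal J_n$. Speeds are bounded, so $\ell_j(\br')\geq c2^{-n^2}r>h^{1/8}$. Hence $\ell_j(\br)>0$. Thus $x'$ lies within $Cr$ of some point $x_l(s)$.

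\emph{Step 2: momenta.} Write $\bar\rho=(x,-v)$ when $\rho=(x,v)$. We show that for each $k<N$,
\begin{equation}\label{close}
|\rho_k'-\Phi^s(\tilde\rho)|\leq r^{1/3}\quad\text{for some }\tilde\rho\in\{\rho_l,\bar\rho_l:l<N\}\text{ and }|s|\leq2t_0.
\end{equation}
By (N2) there is $\tau\in[0,1/2]$ with $|v_k'(\tau)|\geq c_0$. Cut the arcs of $\br$ into $I=O(N)$ pieces, on each of which the momentum varies by at most $c_0/4$. Apply Step 1 at the $I+1$ times $\tau+ir^{1/2}$, $0\leq i\leq I$, which lie in $[0,1]$ for $h$ small. Two of them, say $\tau_1<\tau_2$, are matched with times $s_1,s_2$ of the same piece:
\[|x_k'(\tau_i)-x_l(s_i)|\leq Cr\quad(i=1,2),\qquad r^{1/2}\leq\tau_2-\tau_1\leq CNr^{1/2}.\]
Comparing energies gives $|v_l(s_1)|=|v_k'(\tau_1)|+O(r)\geq c_0/2$. By the choice of the pieces, $|x_l(s_2)-x_l(s_1)|\geq c_0|s_2-s_1|/2$. Therefore $|s_2-s_1|\leq C(\tau_2-\tau_1)$, and Taylor's formula gives
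\[2v_k'(\tau_1)(\tau_2-\tau_1)=2v_l(s_1)(s_2-s_1)+O\big(r+(\tau_2-\tau_1)^2\big).\]
So $v_k'(\tau_1)$ is a real multiple of $v_l(s_1)$ up to $O(Nr^{1/2})$. Comparing norms, $v_k'(\tau_1)=\pm v_l(s_1)+O(Nr^{1/2})$. We flow back by the time $\tau_1$ and use $\overline{\Phi^s(\rho)}=\Phi^{-s}(\bar\rho)$. Since $Nr^{1/2}=o(r^{1/3})$, this proves \eqref{close}.

\emph{Step 3: counting.} Put $m=\lfloor\sqrt n\rfloor$. The map $f$ is Lipschitz and $\br'$ is regular. So \eqref{close} implies, for $0\leq i\leq\min(m,N-k)$ and $h$ small,
\[|\rho'_{k+i}-\Phi^{s+it_0}(\tilde\rho)|\leq C^m(r^{1/3}+h^{1/3})\leq\delta/2.\]
The vector field $H_p$ is bounded on the energy levels involved. We may therefore replace $s$ by the nearest point of a fixed finite set, at the cost of replacing $\delta/2$ by $\delta$. This leaves $O(N)$ choices for $(\tilde\rho,s)$, and then at most $3^{2d}$ choices for each letter $w'_{k+i}$.

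Since $2^m/|\log h|\to\infty$, the block $w'_k\cdots w'_{k+m}$ takes at most $CN3^{2d(m+1)}\leq\kappa^m$ values. The whole itinerary is determined by the blocks starting at $k=0,m,2m,\dots$, the last one being truncated at $N$. It takes at most $\kappa^{N+m}\leq h^{-1}\kappa^N$ values.
\end{proof}

\begin{proposition}\label{second}
Let the $\theta_j$ be independent, with a fixed density in $C_c^\infty((-1,1))$. For $h$ small,
\[\E_\theta\|\cM_\theta^N\|^2\leq Ch^{-2d-1}\kappa^Ne^{Nt_0\cP(1)},\qquad N\leq M|\log h|.\]
\end{proposition}

\begin{proof}
It is enough to bound, for $N\geq1$, the mean squared Hilbert--Schmidt norm of the regular part of \eqref{path}. This is the integral over pairs of regular paths
\[\iint\E_\theta\big[\mathsf a_\theta(\br)\overline{\mathsf a_\theta(\br')}\big]\,\langle\varphi_{\rho_N},\varphi_{\rho_N'}\rangle\langle\varphi_{\rho_0'},\varphi_{\rho_0}\rangle\,d\br\,d\br'.\]
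If $|\rho_0-\rho_0'|>h^{1/3}$, the last factor is $O(h^\infty)$. If $|\ell_j(\br)-\ell_j(\br')|>h^{1/8}$ for some $j$, we integrate by parts $l$ times in $\theta_j$. The phase is linear in $\theta_j$, with slope at least $h^{-1/8}$ in absolute value. By Lemma \ref{kernel} and the Leibniz rule, the expectation is at most
\[C_l(Nh^{1/8})^l\,\mathsf G(\br)\mathsf G(\br').\]
The mass of $\nu$ is bounded by a power of $h$, so the pairs which are not partners contribute $O(h^\infty)$.

The partners contribute at most their $\nu\otimes\nu$-measure. By symmetry, at the cost of a factor $2$ we may keep only the pairs whose itineraries satisfy $\nu_{w'}\leq\nu_w$. For a fixed $\br$, Lemma \ref{partners} bounds the measure of such $\br'$ by $h^{-1}\kappa^N\nu_w$. By \eqref{disp}, the total is at most
\[2h^{-1}\kappa^N\sum_{w\in\cW_N}\nu_w^2\leq Ch^{-2d-1}\kappa^N\sum_{w\in\cW_N}J_w^{-1}.\]
We conclude by Lemma \ref{words}. The $O(h^\infty)$ terms are absorbed because $N\leq M|\log h|$.
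\end{proof}

\subsection{End of the proof of Theorem \ref{decay}}\label{sec:as}

Let $0<\gamma<|\cP(1)|/2$, and choose $t_0$ so that $\kappa e^{t_0\cP(1)}\leq e^{-2\gamma t_0}$ in Proposition \ref{second}. Let the $\omega_{n,j}$ be independent and uniform in $[-1,1]$, and put
\[W^\omega=\sum_{n\geq n_0}\sum_{j\in\mathcal J_n}\omega_{n,j}W_{n,j}.\]
This random function does not depend on $h$. It takes values in a compact set $\cF_0\subset\sV$, and $V_0+\cF_0-\cF_0\subset\cN$ if $n_0$ is large. Fix $V$ with $V+\cF_0\subset\cN$, and write $\cM=\cM_{V+W^\omega}$.

\emph{A fixed value of $h$.} Let $n=\lfloor|\log h|^{1/3}\rfloor\geq n_0$, and condition on the variables of the other scales. Let the $\omega_j'$ be uniform in $[-1-h^{3/4},1+h^{3/4}]$ and the $\theta_j$ as in Proposition \ref{second}, all independent. On $[-1,1]$, the density of $\omega'_j+h^{3/4}\theta_j$ equals $(2+2h^{3/4})^{-1}$. So for any measurable $F\geq0$,
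\[\E F\big((\omega_{n,j})_j\big)\leq(1+h^{3/4})^{\#\mathcal J_n}\,\E_{\omega'}\E_\theta F(\omega'+h^{3/4}\theta).\]
The prefactor tends to $1$. The potentials obtained from $V+W^\omega$ on replacing $\omega_{n,j}$ by $\omega'_j$ are bounded in $\sV$, and they belong to $\cN$ for $h$ small. Applying Proposition \ref{second} to them gives
\begin{equation}\label{mean}
\E\|\cM^N\|^2\leq Ch^{-2d-1}e^{-2\gamma Nt_0},\qquad N\leq M|\log h|.
\end{equation}

\emph{All values of $h$.} For $\rho\in\cU$ we have $\|\partial_h\varphi_\rho\|=O(h^{-2})$ and $\|P_h\varphi_\rho\|=O(1)$. Also $\partial_h(P_h/h)=h^{-2}(P_h+O(1))$. Duhamel's formula gives $\|\partial_h(U(t_0)\varphi_\rho)\|=O(h^{-2})$, so that $\|\partial_h\cM\|\leq Ch^{-d-2}$ by \eqref{wick}. By the Cauchy--Schwarz inequality and \eqref{mean},
\[\E\|\partial_h(\cM^N)\|\leq Ch^{-d-2}\sum_{k<N}\E\big[\|\cM^k\|\,\|\cM^{N-1-k}\|\big]\leq CNh^{-3d-3}e^{-\gamma Nt_0}.\]
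Recall that $M$ is arbitrary. Integrating in $h$, we get for $i$ large and $1\leq N\leq Mi$,
\[\E\sup_{2^{-i-1}\leq h\leq2^{-i}}\|\cM^N\|\leq CN2^{(3d+2)i}e^{-\gamma Nt_0}.\]
By Markov's inequality, the probability that this supremum exceeds $2^{Li}e^{-\gamma Nt_0}$ for some $N\leq Mi$ is $O(i^22^{-i})$. We apply the Borel--Cantelli lemma for each integer $M$. Almost surely, $V+W^\omega$ satisfies \eqref{eq:D} for every $M$ and all small $h$.

With $t_0$ and $\zeta$ fixed this is a Borel property, since $\|\cM_V^N\|$ is continuous in $V$. By Remark \ref{local}, almost every $V$ near $V_0$ satisfies Hypothesis \ref{D} with rate $\gamma$. For each rational $\gamma>0$, countably many such neighbourhoods cover $\{V_0\in\sH:\gamma<|\cP_{V_0}(1)|/2\}$. This proves (ii). \qed

\section{Proof of Theorems \ref{gap} and \ref{main}}\label{sec:proof}

From now on $V$ is fixed. Given $R_1>R$, let
\[\Omega_-=\{(x,v):|x|>R_1,\ x\cdot v<0\}.\]
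This set is open and invariant under the backward flow. The backward trajectory of every point of $\cE\setminus\Gamma^+$ enters it.

\subsection{An a priori estimate}

\begin{proposition}\label{apriori}
Assume Hypothesis \ref{D} with rate $\gamma$, and let $B\in\Psi^{comp}$. There are $C,T_0>0$ and $A_-,A_e,B_1\in\Psi^{comp}$, with $\WF(A_-)\subset\Omega_-$ and $\WF(A_e)\cap\cE=\emptyset$, such that the following holds for every $M$ and $h$ small. If $T_0\leq T\leq M|\log h|$ and $(ih\partial_t-P_h)u=F$, with $u,F\in C([0,T];L^2)$, then
\[\|Bu(T)\|\leq C\min(1,h^{-L}e^{-\gamma T})\sup_{[0,T_0]}\|B_1u\|+CT\mathsf e,\]
where
\[\mathsf e=\sup_{[0,T]}\Big(h^{-1}\|B_1F\|+\|A_-u\|+\|A_eu\|+O(h^\infty)(\|u\|+\|F\|)\Big).\]
\end{proposition}

\begin{proof}
Let $\mathcal K=\WF(B)\cup\supp\zeta$. The sets $\Phi^{-t}(\mathcal K\cap\Gamma^+)$ converge uniformly to $K$. So there is $N_0\geq1$ such that they lie in the interior of $\{\zeta=1\}$ for $t\geq N_0t_0$. Then
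\[\mathcal K'=\bigcup_{N_0t_0\leq t\leq2N_0t_0}\Phi^{-t}(\mathcal K)\setminus\operatorname{int}\{\zeta=1\}\]
is compact and disjoint from $\Gamma^+$. Choose $T_2\geq t_0$ with $\Phi^{-T_2}(\mathcal K')\cap\cE\subset\Omega_-$. Choose $A_-$ and $A_e$ as in the statement, with $A_-+A_e=1$ microlocally near $\Phi^{-T_2}(\mathcal K')$. Put $T_0=T_2+2N_0t_0$, and let $B_1=1$ microlocally near $\bigcup_{0\leq t\leq T_0}\Phi^{-t}(\mathcal K)$.

Write $U=U(t_0)$ and $X_k=BU^{N_0}(\Pi U)^k$, so that $\|X_k\|\leq C$. By Egorov's theorem,
\[X_k(1-\Pi)=Y_kD_k+O(h^\infty),\]
where $\|Y_k\|\leq C$ and $D_k$ belongs to a finite family in $\Psi^{comp}$ with $\WF(D_k)\subset\mathcal K'$. To see this, commute all the propagators to the left when $k\leq N_0$. When $k>N_0$, write $X_k=X_{k-N_0}(\Pi U)^{N_0}$ and do so only in the second factor.

Duhamel's formula and Egorov's theorem give, for $t\geq T_2$,
\[D_ku(t)=D_kU(T_2)u(t-T_2)+O(\mathsf e)=O(\mathsf e),\qquad\Pi u(t)=\Pi Uu(t-t_0)+O(\mathsf e).\]
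Hence $X_ku(t)=X_{k+1}u(t-t_0)+O(\mathsf e)$, uniformly in $k$. In the same way $Bu(T)=X_0u(T-N_0t_0)+O(\mathsf e)$. Choose $N$ so that $s=T-(N_0+N)t_0\in[T_2,T_2+t_0)$. Iterating, we find
\[Bu(T)=X_N\Pi B_1u(s)+O(T\mathsf e).\]
Finally $X_N\Pi=BU^{N_0}\Pi(U\Pi)^N$ has norm at most $C\min(1,h^{-L}e^{-\gamma T})$.
\end{proof}

\begin{corollary}\label{stationary}
Assume Hypothesis \ref{D} with a rate $\gamma'>\gamma$. Let $\chi\in C_c^\infty(\R^d)$ and $k>0$. There are $\delta_0,C>0$, $\tilde\chi\in C_c^\infty(\R^d)$ and $A_-\in\Psi^{comp}$ with $\WF(A_-)\subset\Omega_-$ such that, for $h$ small, $z$ as in \eqref{strip} and $u\in H^2_{loc}$,
\[\|\chi u\|\leq C|\log h|\,h^{-C|\Im z|/h}\big(h^{-1}\|\tilde\chi(P_h-z)u\|+\|A_-u\|\big)+h^k\|\tilde\chi u\|.\]
\end{corollary}

\begin{proof}
Take $B=1$ microlocally near the part of $\cE$ over $\supp\chi$. Apply Proposition \ref{apriori} to $e^{-itz/h}\chi'u$, where $\chi'\in C_c^\infty$ equals $1$ near the supports of the kernels of $B,B_1,A_-,A_e$. Take $T=M|\log h|$ with $(\gamma'-\gamma)M>L+k+1$, and multiply the result by $e^{T|\Im z|/h}\leq e^{\gamma T}$. For $\delta_0$ small and $\tilde\chi=1$ on a large ball, the elliptic estimate gives
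\[\|\chi(1-B)u\|+\|A_eu\|\leq C\|\tilde\chi(P_h-z)u\|+O(h^\infty)\|\tilde\chi u\|.\]
Also $\|(P_h-z)\chi'u\|\leq C\|\tilde\chi(P_h-z)u\|+C\|\tilde\chi u\|$ by elliptic regularity. The corollary follows.
\end{proof}

Let $U^0(t)$ and $R_h^0(z)$ be the free propagator and resolvent. We recall that $\|\chi R^0_h(z)\chi\|=O(h^{-1})$ in the region \eqref{strip}, for any $\chi\in C_c^\infty(\R^d)$.

\begin{lemma}\label{incoming}
Let $A_-\in\Psi^{comp}$ with $\WF(A_-)\subset\Omega_-$. Then $A_-U(t)1_{B_{R_1}}$ and $A_-R_h^0(z)1_{B_{R_1}}$ are $O(h^\infty)$, uniformly for $0\leq t\leq M|\log h|$ and $z$ as in \eqref{strip}.
\end{lemma}

\begin{proof}
Modulo $O(h^\infty)$, $A_-=\Op(\psi)$ with $\psi$ supported in a fixed compact subset of $\Omega_-$. The free Egorov theorem is exact: $A_-U^0(t)=U^0(t)\Op(\psi(x+2tv,v))$. This symbol is supported in $\{|x|\geq R_1+c\}$, and its derivatives grow polynomially in $t$. So $A_-U^0(t)1_{B_{R_1}}=O(h^\infty)$. The first claim follows from
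\[U(t)=U^0(t)-\frac ih\int_0^tU^0(t-s)VU(s)\,ds.\]

For $|y|\leq R_1$ and $x$ in a compact subset of $\{|x|>R_1\}$, the Hankel function kernel of $R^0_h(z)$ equals $e^{i\sqrt{\Re z}\,|x-y|/h}$ times an amplitude whose $x$-derivatives are all $O(h^{-(d+1)/2})$. The $x$-gradient $v$ of the phase satisfies $x\cdot v>0$. The second claim follows by non-stationary phase.
\end{proof}

\subsection{The resolvent}\label{sec:res}

Assume Hypothesis \ref{D} with a rate $\gamma'>\gamma$. We may suppose that $\chi=1$ on $B_R$ and $\supp\chi\subset B_{R_1}$. Let $F\in L^2$, and let $u$ solve $u=R_h^0(z)(\chi F-Vu)$. Then $(P_h-z)u=\chi F$, and
\[\|\tilde\chi u\|\leq Ch^{-1}(\|F\|+\|\chi u\|),\qquad\|A_-u\|=O(h^\infty)(\|F\|+\|\chi u\|).\]
Corollary \ref{stationary} with $k=2$ gives, for $h$ small,
\[\|\chi u\|\leq C|\log h|\,h^{-1-C|\Im z|/h}\|F\|.\]
At a resonance there would be a non-zero solution with $F=0$. But then $\chi u=0$, so $Vu=0$ and $u=0$. Hence there is no resonance in \eqref{strip}, and taking $u=R_h(z)\chi F$ gives \eqref{res}. Together with Theorem \ref{decay}(ii), this proves Theorem \ref{gap}. \qed

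\subsection{Decomposition of $\chi E_h^\xi$}

We now assume the hypotheses of Theorem \ref{main}. Take $R_0\geq R$ with $\supp\chi\subset B_{R_0}$, and put $R_1=R_0+4$. Let $\chi_0\in C_c^\infty(B_{R_1};[0,1])$ equal $1$ on $B_{R_0+3}$. Define
\[g=\frac ih[P_h,\chi_0]e_\xi=be_\xi,\qquad b=2\xi\cdot\nabla\chi_0-ih\Delta\chi_0.\]
Then $E_h^\xi=(1-\chi_0)e_\xi+E^1$, where $E^1=-ihR_h(1)g$. In particular $\chi E_h^\xi=\chi E^1$. We approximate $E^1$ by
\[E_T^1=\int_0^T\tilde U(t)g\,dt,\]
which satisfies
\begin{equation}\label{error}
(P_h-1)(E^1-E^1_T)=-ih\tilde U(T)g.
\end{equation}

For $0\leq t\leq1$, the free evolution $e^{it/h}U^0(t)g=(e^{iht\Delta}b)(\cdot-2t\xi)\,e_\xi$ is $O(h^\infty)$ on $B_R$. It therefore equals $\tilde U(t)g+O(h^\infty)$. Integrating in $t$,
\[E^1_1=\big(\chi_0-(e^{ih\Delta}\chi_0)(\cdot-2\xi)\big)e_\xi+O(h^\infty)=a_he_\xi+O(h^\infty).\]
Here $a_h$ is a compactly supported classical symbol vanishing on $B_{R_0+1}$, obtained by expanding $e^{ih\Delta}$ in powers of $h$. Consequently
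\begin{equation}\label{sum}
E_N^1=\sum_{n<N}u_n+O(h^\infty),\qquad N\leq M|\log h|.
\end{equation}

\subsection{Evolution of the Lagrangian state}

\begin{lemma}\label{state}
There is $c>0$ with the following property. For every $\chi'\in C_c^\infty(\R^d)$ there is $C$ such that, for every $M$ and $h$ small,
\[\|\chi'U(t)g\|\leq Ce^{-ct},\qquad0\leq t\leq M|\log h|.\]
\end{lemma}

\begin{proof}
Since $V=0$ near $\supp b$, we have $(P_h-1)^kg=O(h^k)$ for all $k$. So for $\vartheta\in C_c^\infty(\R)$ equal to $1$ near $1$, we have $U(t)g=\vartheta(P_h)U(t)g+O(h^\infty)$, uniformly in $t$. This has two consequences. First, $A_eU(t)g=O(h^\infty)$ whenever $\WF(A_e)\cap\cE=\emptyset$. Second, we may replace $\chi'$ by $B=\chi'\vartheta(P_h)$, which belongs to $\Psi^{comp}$ modulo $O(h^\infty)$.

Consider $x\in\supp b$. If $x\cdot\xi\geq0$, the point $(x,\xi)$ escapes freely. If $x\cdot\xi<0$, it equals $\rho_{\xi,y}(\tau)$, where $x=y+(2\tau-R)\xi$ and $\tau$ is bounded. By Hypothesis \ref{escape} and \eqref{egorov},
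\[\|\chi'U(t)g\|\leq Ce^{-\beta t/2}+Che^{\lambda_2t}\qquad(t\geq0).\]
Put $\epsilon=(\lambda_2+\beta)^{-1}$ and $s=\epsilon|\log h|$. For every cut-off, the right side is $O(e^{-\beta t/2})$ when $t\leq s+T_0$.

For $t\geq s+T_0$, apply Proposition \ref{apriori} to $U(s+\cdot)g$. By Lemma \ref{incoming} and the first paragraph, $\mathsf e=O(h^\infty)$. Hence
\[\|\chi'U(t)g\|\leq Ch^{\beta\epsilon/2}\min(1,h^{-L-\gamma\epsilon}e^{-\gamma t})+O(h^\infty).\]
We now use $\min(1,X)\leq X^\alpha$, with $\alpha\in(0,1]$ such that $\alpha(L+\gamma\epsilon)\leq\beta\epsilon/2$. The lemma follows with $c=\min(\beta/2,\alpha\gamma)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

Fix $M$, and put $k=cM+1$ and $T'=k|\log h|/c$. Apply Corollary \ref{stationary} with $z=1$ to $u=E^1-E^1_{T'}$. By section \ref{sec:res}, $E^1$ is $O(|\log h|)$ in $L^2_{loc}$, and so is $u$. Since $E^1=R_h^0(1)(-ihg-VE^1)$, Lemma \ref{incoming} gives $A_-u=O(h^\infty)$. By \eqref{error} and Lemma \ref{state},
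\[\|\chi(E^1-E^1_{T'})\|=O(h^k|\log h|),\]
which is at most $h^{cM}$ for $h$ small. For $0\leq T\leq M|\log h|$, a second use of Lemma \ref{state} gives
\begin{equation}\label{tail}
\|\chi(E_h^\xi-E^1_T)\|\leq h^{cM}+\int_T^{T'}\|\chi U(t)g\|\,dt\leq Ce^{-cT}.
\end{equation}
With \eqref{sum}, this is the first estimate of \eqref{expansion}. The second follows by subtracting two consecutive cases. Apart from Hypothesis \ref{escape}, all the estimates used are uniform in $\xi$. \qed

\section{Semiclassical measures}\label{sec:SC}

In view of Theorems \ref{classical} and \ref{decay}, Theorem \ref{measure} follows from the next statement.

\begin{proposition}
Under the hypotheses of Theorem \ref{main}, the measure $\mu^\xi$ is locally finite and \eqref{eq:measure} holds. The constants depend on $\xi$ only through those of Hypothesis \ref{escape}.
\end{proposition}

\begin{proof}
The rays $\rho_{\xi,y}(t)$ avoid a given compact set for $t$ sufficiently negative. By Hypothesis \ref{escape}, the set of $y$ for which $\rho_{\xi,y}(t)$ belongs to it has measure $O(e^{-\beta t})$. So $\mu^\xi$ is locally finite.

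Let $T=\epsilon|\log h|$, with $\epsilon=1/(3\lambda_2)$. Put $\chi_T=\chi_0(\cdot/(2+T))$. This function equals $1$ on $B_{R_1}$ and on $B_{R_0+2T+1}$. Set
\[F_T=(\chi_T-\chi_0)e_\xi,\qquad g_T=\frac ih[P_h,\chi_T]e_\xi.\]
The Sobolev norms of the amplitudes of $F_T$ and $g_T$ are bounded by powers of $T$. So for these states, and $t\leq T$, the error in \eqref{egorov} is $O(h^{2/3}T^C)$.

We have $(P_h-1)F_T=ih(g-g_T)$, and hence
\[\tilde U(T)F_T=F_T+E^1_T-\int_0^T\tilde U(t)g_T\,dt.\]
Note that $\chi F_T=0$. The trajectories issued from $(x,\xi)$ with $x\in\supp g_T$ do not reach $B_{R_0}$ before time $T$. Using the energy localization as in Lemma \ref{state}, and then \eqref{egorov}, we get $\chi\tilde U(t)g_T=O(h^{2/3}T^C)$. By \eqref{tail},
\[\chi E_h^\xi=\chi\tilde U(T)F_T+O(h^{c\epsilon}+h^{1/2}).\]

The left side is bounded, and $\bar\chi\Op(\psi)\chi=\Op(\tilde\psi)+O(h)$ with $\tilde\psi=|\chi|^2\psi$. Another use of \eqref{egorov} yields
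\[\langle\Op(\psi)\chi E_h^\xi,\chi E_h^\xi\rangle=\int_{\R^d}\tilde\psi(\Phi^T(x,\xi))\,(\chi_T-\chi_0)^2(x)\,dx+O(h^{c\epsilon}+h^{1/2}).\]
Where the integrand is non-zero, we have $R_0<|x|\leq R_0+2T$ and $x\cdot\xi<0$. Thus $\chi_T(x)=1$, and $\Phi^T(x,\xi)=\rho_{\xi,y}(t)$ with $x=y+(2(t-T)-R)\xi$. The integral equals
\[2\int_{\xi^\perp}\int_{-\infty}^{T+R/2}\tilde\psi(\rho_{\xi,y}(t))\,(1-\chi_0)^2\big(y+(2(t-T)-R)\xi\big)\,dt\,dy.\]
The weight lies in $[0,1]$, and it equals $1$ for $t\leq T-R_1$. So the integral differs from $\int\tilde\psi\,d\mu^\xi$ by $O(e^{-\beta T})=O(h^{\beta\epsilon})$.
\end{proof}

\end{document}
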